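\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ms}{\operatorname{ms}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gl}{\nabla_{\!\lambda}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sect}[1]{\bigbreak\begin{center}\textbf{\Large #1}\end{center}}
\newcommand{\head}[1]{\medbreak\noindent\textbf{#1}\ \ }

\begin{document}

\title{Uniqueness in the Calder\'on Problem with Partial Data\\ for Bounded $H^1$ Conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in dimension $n\geq3$, a conductivity which is bounded above and below and has one square integrable derivative is determined by the partial boundary measurements of Kenig, Sj\"ostrand and Uhlmann. As in earlier work on this problem, the conductivities are assumed to agree to first order at the unmeasured part of the boundary. They need not be continuous. For a strictly convex body the currents may be measured on an arbitrarily small open set.
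\end{abstract}
{\bf MR Subject Classification:}\ \ 35R30.

\sect{\S 1.\ Introduction}

Calder\'on \cite{Cal} asked whether the conductivity inside a body can be recovered from the voltages and currents on its surface. Electrical impedance tomography, the imaging method built on this question, meets two difficulties in practice: the electrodes reach only part of the surface, and the conductivity is rough. This paper treats the two together.

Let $\Omega\subset\R^n$, $n\geq3$, be a bounded domain with $C^2$ boundary and outer unit normal $\nu$, and let $\gamma$ be a real function with $0<c\leq\gamma\leq c^{-1}$. A voltage $f\in H^{1/2}(\partial\Omega)$ induces the potential $u\in H^1(\Omega)$ with
\[
\dv(\gamma\nabla u)=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=f. \tag{1.1}
\]
The Dirichlet-to-Neumann map $\Lambda_\gamma f=\gamma\partial_\nu u$ is understood weakly:
\[
\langle\Lambda_\gamma f,v|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla v\,dx,\qquad v\in H^1(\Omega). \tag{1.2}
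\]

Sylvester and Uhlmann \cite{SU} showed that $\Lambda_\gamma$ determines a smooth $\gamma$, using complex geometrical optics (CGO) solutions. The regularity was lowered to about $3/2$ derivatives in \cite{B1,PPU,BT}. Haberman and Tataru \cite{HT} reached $C^1$ by averaging over the parameters of the solutions. Caro and Rogers \cite{CR} treated Lipschitz conductivities, and Haberman \cite{H} treated bounded $W^{1,n}$ conductivities for $n=3,4$. Recent preprints deal with $W^{1,n}$ in $\R^n$ \cite{CJLT} and with a range of H\"older exponents for $n=3$ \cite{Hol}. Boundedness alone does not suffice when $n=3$ \cite{O2}.

With partial data much more regularity has been needed. For $x_0\notin\overline\Omega$, the back and front faces of $\Omega$ are
\[
\partial\Omega_\pm(x_0)=\{x\in\partial\Omega:\ \pm(x-x_0)\cdot\nu(x)\geq0\}.
\]
Bukhgeim and Uhlmann \cite{BU} proved uniqueness for $C^2$ conductivities when the currents are measured near the front face seen from a point at infinity. Kenig, Sj\"ostrand and Uhlmann \cite{KSU} allowed any $x_0$ outside the convex hull of $\overline\Omega$, and also confined the voltages to a neighbourhood of the back face. The theorem of \cite{BU} was extended to $W^{3/2+\delta,2n}$ by Knudsen \cite{K}, and to $C^1\cap H^{3/2}$ by Zhang \cite{Z}, who expected an analogue for the weights of \cite{KSU}. Krupchyk and Uhlmann \cite{KU} obtained one, with voltages on the whole boundary, in the classes $C^{1,\delta}\cap H^{3/2}$ and $W^{1,\infty}\cap H^{3/2+\delta}$; see also \cite{R}. In \cite{K,Z,KU} the conductivities and their normal derivatives are assumed to agree on the unmeasured boundary. For $C^\infty$ conductivities, a recent preprint \cite{O1} proves uniqueness from one arbitrary patch. Thus these partial data results require a bounded gradient and at least $3/2$ derivatives.

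We remove both requirements. An $H^1$ function has no normal derivative, so we state the agreement condition in the mean. Put $d(x)=\operatorname{dist}(x,\partial\Omega)$. We say that $\gamma_1$ and $\gamma_2$ \emph{agree to first order} at a compact set $Z\subset\partial\Omega$ if, for some open set $U\subset\R^n$ containing $Z$,
\[
\int_{\{x\in U\cap\Omega:\ d(x)<\rho\}}|\gamma_1-\gamma_2|\,dx=o(\rho^2)\qquad\text{as }\rho\to0. \tag{1.3}
\]
This holds for $C^1$ conductivities whose values and normal derivatives agree on a neighbourhood of $Z$ in $\partial\Omega$.

\head{Theorem 1.1}
\emph{Let $\Omega\subset\R^n$, $n\geq3$, be a bounded domain with $C^2$ boundary, and let $x_0$ lie on a straight line which does not meet $\overline\Omega$. Let $\Gamma_D\supset\partial\Omega_+(x_0)$ and $\Gamma_N\supset\partial\Omega_-(x_0)$ be open subsets of $\partial\Omega$. Let $\gamma_1,\gamma_2\in H^1(\Omega)\cap L^\infty(\Omega)$ be real, with $\gamma_j\geq c>0$, and let them agree to first order at $\partial\Omega\setminus(\Gamma_D\cap\Gamma_N)$. If}
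\[
\Lambda_{\gamma_1}f|_{\Gamma_N}=\Lambda_{\gamma_2}f|_{\Gamma_N}\quad\text{for all }f\in H^{1/2}(\partial\Omega)\text{ with }\supp f\subset\Gamma_D, \tag{1.4}
\]
\emph{then $\gamma_1=\gamma_2$.}
\medbreak

Every point outside the convex hull of $\overline\Omega$ is admissible. Taking $x_0$ far away and $\Gamma_D=\partial\Omega$, we recover the theorem of \cite{Z}. If $\Omega$ is strictly convex and $x_0$ approaches a boundary point, the front face shrinks to that point. This gives the following.

\head{Corollary 1.2}
\emph{Let $\Omega$ be strictly convex and let $\Gamma\subset\partial\Omega$ be any nonempty open set. Two conductivities in the class of Theorem 1.1 which agree to first order at $\partial\Omega\setminus\Gamma$, and satisfy $\Lambda_{\gamma_1}f|_\Gamma=\Lambda_{\gamma_2}f|_\Gamma$ for all $f$, are equal.}
\medbreak

The class $H^1\cap L^\infty$ contains the Lipschitz and the bounded $W^{1,n}$ conductivities of the full data theorems quoted above. We do not remove (1.3), and we do not treat the case in which voltages and currents are both confined to one small patch.

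The proof does not use unique continuation, or a Carleman estimate for $\gamma_j$ valid for all functions. At frequency $\lambda$ there are about $\lambda^{n-2}$ independent harmonic CGO solutions $|x-y|^\ell Y$, where $Y$ is a spherical harmonic of degree $\ell\sim\lambda$. We prove a Carleman estimate for $\gamma_j$ on a subspace of codimension $o(\lambda^{n-2})$. Hence a subspace containing almost the full dimension of these solutions can be corrected to exact solutions. We then take a trace in the integral identity, and the missing solutions do not affect its limit.

Several ingredients are borrowed. The logarithmic weight and the reflected waves come from \cite{KSU}, and the boundary Carleman estimate of Lemma 4.1 is a version of those in \cite{BU,KSU}. The regularized Liouville transformation is that of \cite{PPU,K,Z}. Norms adapted to the symbol, and averaging over the weight, are due to \cite{HT}. Lemma 2.3 is a velocity averaging estimate in the manner of \cite{GLPS}. Counting exceptional directions by a Hilbert--Schmidt norm is the Birman--Schwinger argument, see \cite{S}.

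Section 2 contains the approximation of the conductivities and two averaging estimates. Approximate CGO solutions are studied in Section 3. In Section 4 we prove the Carleman estimate and construct exact solutions. Theorem 1.1 is proved in Section 5.

\sect{\S 2.\ Preliminary Results}

From now on the hypotheses of Theorem 1.1 are in force. Functions may be complex, dot products are bilinear, and $\|\cdot\|$ is an $L^2$ norm.

By a theorem of Brown \cite{B2}, if $\gamma\in W^{1,1}(\Omega)$ is bounded above and below, then its trace at almost every boundary point is determined by the numbers $\langle\Lambda_\gamma f,\bar f\rangle$ with $f$ supported in any neighbourhood of that point. So the traces of $\gamma_1,\gamma_2$ agree on $\Gamma_D\cap\Gamma_N$. By (1.3) they agree on the rest of $\partial\Omega$. Put $\varphi_j=\frac12\log\gamma_j$. Then
\[
g=\varphi_1-\varphi_2\in H^1_0(\Omega)\cap L^\infty(\Omega).
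\]
Extend $g$ by zero, and $\varphi_2$ to a bounded $H^1$ function supported in a small neighbourhood of $\overline\Omega$. This extends $\varphi_1=\varphi_2+g$ and $\gamma_j=e^{2\varphi_j}$.

Let $\lambda$ be a large power of $2$. Let $\eta\geq0$ be an even mollifier supported in the unit ball, and $\eta_\lambda=\lambda^n\eta(\lambda\,\cdot)$. With $g'=g1_{\{d\leq2/\lambda\}}$, define
\[
\varphi_{1\lambda}=\eta_\lambda*(\varphi_1-g'),\qquad \varphi_{2\lambda}=\eta_\lambda*\varphi_2,
\]
\[
s_j=e^{\varphi_{j\lambda}},\quad A_j=\nabla\varphi_{j\lambda},\quad h_j=\gamma_js_j^{-2}-1,\quad q_j=\dv A_j+|A_j|^2,
\]
\[
\omega_0=\sum_{j=1}^2\big(|h_j|+\lambda^{-2}|q_j|\big),\qquad
\omega_\Delta=|h_1-h_2|+\lambda^{-1}|A_1-A_2|+\lambda^{-2}|q_1-q_2|.
\]

\head{Lemma 2.1}
\emph{(i) We have $1+h_j\geq C^{-1}$, $\omega_0\leq C$, $|A_j|\leq C\lambda$, and $A_j\to\nabla\varphi_j$ in $L^2$. Also $s_1=s_2$ near $\R^n\setminus\Omega$.}

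\emph{(ii) Let $\varepsilon=\lambda\|\omega_0\|+\lambda^{-1/2}$. There is a sequence $\lambda\to\infty$ along which $\delta:=\varepsilon\sqrt{\log\lambda}\to0$.}

\emph{(iii) For compact $E\subset U$ and $c>0$, $\ \lambda^2\int_{E\cap\Omega}\omega_\Delta e^{-c\lambda d}dx\to0$.}

\head{Proof}
Sum over the powers of $2$. Hardy's inequality gives $\sum_\lambda\lambda^2\|g'\|^2\leq C\|g/d\|^2<\infty$. This and the boundedness of $\varphi_j$ give (i). Since $|1-\hat\eta(\xi)|\leq C\min(1,|\xi|^2)$, Plancherel's theorem then yields
\[
\sum_\lambda\big(\lambda^2\|\varphi_j-\varphi_{j\lambda}\|^2+\lambda^{-2}\|\nabla^2\varphi_{j\lambda}\|^2\big)<\infty .
\]
We have $|h_j|\leq C|\varphi_j-\varphi_{j\lambda}|$, and the Gagliardo--Nirenberg inequality gives
\[
\||A_j|^2\|\leq C\|\varphi_{j\lambda}\|_{L^\infty}\|\nabla^2\varphi_{j\lambda}\|.
\]
Thus $\sum_\lambda\varepsilon^2<\infty$. As $\sum_\lambda1/\log\lambda=\infty$, (ii) follows.

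Finally $\omega_\Delta(x)\leq C|g(x)|+C\lambda^n\int_{B(x,1/\lambda)}|g|$. The expression in (iii) is therefore at most $C\lambda^2\int_{U\cap\Omega}|g|e^{-c\lambda d}dx$, which tends to zero by (1.3). \hfill$\square$
\medbreak

We keep $\lambda$ in the sequence of (ii), and set
\[
K=\Big(\frac{\log\lambda}{\delta}\Big)^{1/2},\qquad \omega=\omega_0+\frac{|A_1|+|A_2|}{K\lambda}.
\]
Then $\omega\leq C$, $K^2\geq\log\lambda$, and
\[
\|\omega\|^2\lambda^2\log\lambda\leq C\delta,\qquad \varepsilon K=\sqrt\delta\to0,\qquad K^2/\lambda\to0. \tag{2.1}
\]
Write $\gl v=(\nabla v,\lambda v)$. On a domain $G$ consider the forms
\[
a_0(v,w)=\int_G\nabla v\cdot\nabla w,\qquad a_j(v,w)=\int_G\gamma_j\nabla\frac v{s_j}\cdot\nabla\frac w{s_j},
\]
\[
\cV_j(v,w)=\int_G h_j(\nabla v-A_jv)\cdot(\nabla w-A_jw)+q_jvw .
\]
If $v$ or $w$ belongs to $H_0^1(G)$, an integration by parts gives
\[
a_j=a_0+\cV_j,\qquad |\cV_j(v,w)|\leq C\int_G\omega_0|\gl v||\gl w|. \tag{2.2}
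\]

Next we fix the geometry. Let $\Sigma_1,\Sigma_2\subset U$ be compact neighbourhoods in $\partial\Omega$ of $\partial\Omega\setminus\Gamma_D$ and $\partial\Omega\setminus\Gamma_N$, so small that
\[
(-1)^j(x-x_0)\cdot\nu(x)>0\quad\text{on }\Sigma_j .
\]
They may be empty. Choose cutoffs $\chi_j,\tilde\chi_j\in C_c^\infty(U)$, supported in a thin neighbourhood of $\Sigma_j$, with $\chi_j=1$ near $\Sigma_j$ and $\tilde\chi_j=1$ on $\supp\chi_j$. Push $\partial\Omega$ slightly outward, except near $\supp\tilde\chi_j$. This gives $C^2$ domains $\Omega_j\supset\Omega$ which coincide with $\Omega$ near $\supp\tilde\chi_j$ and satisfy $\overline\Omega\subset\Omega_1\cup\Omega_2$. Fix open sets $O_j\Subset\Omega_j$ which cover $\overline\Omega$.

Let $X\not\ni x_0$ be a compact set containing $\Omega_1$, $\Omega_2$ and the supports of all $\varphi_{j\lambda}$. Let $B_0$ be a small ball centred at $x_0$ whose closure misses $X$. We denote by $x^*$ the mirror image of $x$ across $\partial\Omega$ along the normal. For $y\in B_0$ and $x\in\Omega\cap\supp\tilde\chi_j$, the line through $y$ and $x$ crosses $\partial\Omega$ transversally at a distance from $x$ comparable to $d(x)$. Moreover, for some $c_0>0$,
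\[
(-1)^j\log\frac{|x^*-y|}{|x-y|}\geq2c_0d(x). \tag{2.3}
\]
Put $\rho_j=\tilde\chi_je^{-c_0\lambda d}$.

For $y\in B_0$ we use the coordinates $x=y+r\theta$, $r=e^t$, on the cylinder $\R\times S^{n-1}$. The measure $d\theta$ has mass one. A hat denotes the Fourier transform in $t$, with dual variable $\sigma$, except in the proof of Lemma 2.3. Let $\cH_k$ be the space of spherical harmonics of degree $k$. It has dimension $N_k\sim(1+k)^{n-2}$, orthogonal projection $\Pi_k$, and reproducing kernel $Z_k(\theta\cdot\theta')$. For distributions supported in a fixed compact set not containing $y$, uniformly in $y$,
\[
\|F\|^2_{H^s(\R^n)}\sim\sum_k\int(1+\sigma^2+k^2)^s\|\Pi_k\hat F(\sigma)\|^2d\sigma .
\]
We write $\E$ for the average over $y\in B_0$ and over the integers $\ell\in[\lambda,2\lambda]$. Constants are independent of $\lambda$, $\ell$ and $y$.

Define $W(a,b,k)$ by $Z_aZ_b=\sum_kW(a,b,k)Z_k$. If $(Y_\iota)$ is an orthonormal basis of $\cH_a$, then
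\[
\sum_\iota\|\Pi_b(fY_\iota)\|^2=\iint f(\theta)\overline{f(\theta')}Z_aZ_b\,d\theta\,d\theta'=\sum_kW(a,b,k)\|\Pi_kf\|^2. \tag{2.4}
\]
In particular $W\geq0$ and $\sum_bW(a,b,k)=N_a$.

\head{Lemma 2.2}
\emph{For $1\leq J\leq\lambda/4$ and all $k$,}
\[
\sum_{\lambda-1\leq a\leq2\lambda+1}\ \sum_{|b-a|\leq J}W(a,b,k)\leq C\lambda^{n-1}\frac J{J+k}. \tag{2.5}
\]
\emph{For each even $k$ there is $c_k>0$ such that $W(\ell,\ell,k)\geq c_kN_\ell$ for large $\ell$.}

\head{Proof}
Let $\alpha=(n-2)/2$. In terms of Gegenbauer polynomials, $Z_k=\frac{k+\alpha}\alpha C_k^\alpha$. By Dougall's linearization formula \cite[Theorem 6.8.2]{AAR}, $W$ vanishes unless $a+b+k=2s$ is even and $s\geq a,b,k$. In that case
\[
W=\frac{(a+\alpha)(b+\alpha)}{\alpha(s+\alpha)}\,\frac{(\alpha)_{s-a}(\alpha)_{s-b}(\alpha)_{s-k}}{(s-a)!\,(s-b)!\,(s-k)!}\,\frac{(2\alpha)_s}{(\alpha)_s}\,\frac{k!}{(2\alpha)_k}.
\]
With $\langle x\rangle=1+x$, Stirling's formula gives
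\[
W\sim\langle a\rangle\langle b\rangle\langle k\rangle^{1-2\alpha}\big(\langle s\rangle\langle s-a\rangle\langle s-b\rangle\langle s-k\rangle\big)^{\alpha-1}.
\]
This proves the last assertion. For $k\leq2J$, (2.5) follows from $\sum_bW=N_a$. For $k>2J$ the nonzero terms have $s\sim\lambda$ and $s-a\sim s-b\sim k$, so that $W\leq C\lambda^{1+\alpha}k^{-1}\langle s-k\rangle^{\alpha-1}$. Summing over $a$ with $b-a$ fixed gives $C\lambda^{1+2\alpha}/k$, and there are at most $3J$ values of $b-a$. \hfill$\square$
\medbreak

Fix $\beta\in C_c^\infty(-1,1)$ with $\beta\geq0$ and $\int\beta=1$. For $J\geq1$ define
\[
B_JF(x)=\int J\beta(Js)F\big(y+e^s(x-y)\big)\,ds .
\]
This is a Fourier multiplier in $t$, whose symbol has modulus at least $1/2$ for $|\sigma|\leq J$.

\head{Lemma 2.3}
$\displaystyle\int_{B_0}\|B_JF\|_{H^{-1/2}}^2\,dy\leq CJ\|F\|^2_{H^{-1}}$.

\head{Proof}
The Euclidean Fourier transform of $B_JF$ is
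\[
\int J\beta(Js)e^{-ns}e^{-i(1-e^{-s})\xi\cdot y}\hat F(e^{-s}\xi)\,ds .
\]
Integrate its squared modulus over $y\in B_0$. Use Plancherel's theorem in the single variable $\xi\cdot y$ if $|\xi|\geq1$, and the Cauchy--Schwarz inequality otherwise. The result is at most
\[
C(1+|\xi|)^{-1}J^2\int\beta(Js)^2|\hat F(e^{-s}\xi)|^2ds .
\]
Multiply by $(1+|\xi|)^{-1}$ and integrate in $\xi$. \hfill$\square$

\sect{\S 3.\ Approximate CGO Solutions}

Put $m_1=r^\ell$ and $m_2=r^{2-n-\ell}$, so that $m_1m_2\sim1$ on $X$. For $Y\in\cH_\ell$ the functions
\[
e_j=e_j(Y)=m_jY(\theta)
\]
are harmonic away from $y$. On $\Omega_j$ define the reflected wave $e_j^*(x)=\chi_j(x)e_j(x^*)$. Then $f_j=e_j-e_j^*$ vanishes on $\Sigma_j$. We use the norms
\[
\|v\|_j=\|m_j^{-1}\gl v\|_{L^2(G)},\qquad
[w]_j^2=\sum_k\int\big(1+\sigma^2+(k-\ell)^2\big)\big\|\Pi_k\widehat{(w/m_j)}(\sigma)\big\|^2d\sigma .
\]
In the second, $w\in H_0^1(G)$ is extended by zero.

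If $f$ is a linear map from $\cH_\ell$ to a Hilbert space, its \emph{mean square} is
\[
\ms(f)=\Big(N_\ell^{-1}\sum_\iota|f(Y_\iota)|^2\Big)^{1/2},
\]
where $(Y_\iota)$ is any orthonormal basis. We use the same notation for the Hilbertian seminorm $|f(Y)|$. The addition theorem and (2.3) give, at each point,
\[
\ms(\gl e_j)\leq C\lambda m_j,\qquad \ms(\gl e_j^*)\leq C\lambda m_j\rho_j^2. \tag{3.1}
\]

For a bilinear form $L$ on $\cH_\ell$ with singular values $\mu_\iota$, put $|L|_p=(N_\ell^{-1}\sum\mu_\iota^p)^{1/p}$. Then $|L|_1\leq|L|_2$. Since a form of rank one has a single nonzero singular value,
\[
L(Y,Y')=\int f(Y)\cdot f'(Y')\,dx\quad\Longrightarrow\quad|L|_1\leq\int\ms(f(x))\ms(f'(x))\,dx. \tag{3.2}
\]
For a distribution $F$ supported in $X$ define
\[
T(F)(Y,Y')=\langle F,e_1(Y)e_2(Y')\rangle,\qquad
\cA_\ell(F)^2=\frac1{N_\ell}\sum_{\iota,b}\int\frac{\|\Pi_b(\hat F(\sigma)Y_\iota)\|^2}{1+\sigma^2+(b-\ell)^2}\,d\sigma .
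\]

\head{Lemma 3.1}
\emph{Let $F$ be independent of $y$ and $\ell$, and let $\ell'=\ell$ or $\ell\pm1$. Then}
\[
\E\,\cA_{\ell'}(F)^2\leq C\log\lambda\,\|F\|^2_{H^{-1}},\qquad
\E\,|T(F)|_2^2\leq C\|F\|_{H^{-1}}^2,\qquad |T(F)|_1\leq C\|F\|_{L^1}.
\]

\head{Proof}
By (2.4),
\[
N_{\ell'}\cA_{\ell'}(F)^2=\sum_k\int\|\Pi_k\hat F(\sigma)\|^2\sum_b\frac{W(\ell',b,k)}{1+\sigma^2+(b-\ell')^2}\,d\sigma .
\]
With $J$ running over the powers of $2$ in $[1,\lambda/4]$,
\[
\frac1{1+\sigma^2+(b-\ell')^2}\leq C\sum_JJ^{-2}1_{\{|\sigma|\leq J,\ |b-\ell'|\leq J\}}+\frac C{\lambda^2+\sigma^2+(b-\ell')^2}.
\]
Where $W\neq0$ we have $k\leq b+\ell'$, so the last term is at most $C(1+\sigma^2+k^2)^{-1}$. It contributes $C\|F\|^2_{H^{-1}}$ to $\cA_{\ell'}(F)^2$. After averaging in $\ell$, (2.5) bounds the contribution of each $J$ by
\[
\frac CJ\sum_k\int_{|\sigma|\leq J}\frac{\|\Pi_k\hat F(\sigma)\|^2}{J+k}\,d\sigma\leq\frac CJ\|B_JF\|^2_{H^{-1/2}}.
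\]
Lemma 2.3 now gives the first estimate, as there are $O(\log\lambda)$ values of $J$.

Up to a constant, $T(F)(Y,Y')=\int F^\natural YY'd\theta$, where $F^\natural=\int Fe^{2t}dt$. By (2.4) and (2.5) with $J=1$, the average of $|T(F)|_2^2$ in $\ell$ is at most $C\|F^\natural\|^2_{H^{-1/2}(S^{n-1})}$. Since $(B_1F)^\natural$ is a fixed positive multiple of $F^\natural$, this is at most $C\|B_1F\|^2_{H^{-1/2}}$. Lemma 2.3 gives the second estimate. The third follows from (3.2). \hfill$\square$
\medbreak

Let $\{i,j\}=\{1,2\}$, and let $w$ be supported in a fixed bounded interval of $t$. Multiplication by a fixed power of $r$ changes $[w]_i$ by a bounded factor. Also $\partial_pe_j(Y)=r^{-1}m_jY^p$, where $Y\mapsto Y^p$ maps $\cH_\ell$ to $\cH_{\ell+(-1)^j}$ with norm at most $C\lambda$. So, by the Cauchy--Schwarz inequality, there are Hilbertian seminorms $\Phi_F$ and $\Phi_{F,p}$ on $\cH_\ell$ with
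\[
\begin{aligned}
|\langle F,e_j(Y)w\rangle|&\leq\Phi_F(Y)[w]_i,&\quad \ms(\Phi_F)&\leq C\cA_\ell(F),\\
|\langle F,\partial_pe_j(Y)w\rangle|&\leq\Phi_{F,p}(Y)[w]_i,& \ms(\Phi_{F,p})&\leq C\lambda\cA_{\ell+(-1)^j}(F).
\end{aligned} \tag{3.3}
\]

\head{Lemma 3.2}
\emph{There are Hilbertian seminorms $\Phi_j,\Phi_j'$ on $\cH_\ell$ such that, for $w\in H_0^1(\Omega_j)$,}
\[
|a_j(f_j(Y),w)|\leq\Phi_j(Y)\Big([w]_i+\big\|(\omega+\rho_j)m_i^{-1}\gl w\big\|\Big), \tag{3.4}
\]
\[
|a_j(f_j(Y),w)|\leq\Phi_j'(Y)\|w\|_i. \tag{3.5}
\]
\emph{They satisfy $\ms(\Phi_j')\leq C\varepsilon$ and $\ms(\Phi_j)\leq\kappa$, where $\kappa=\kappa(y,\ell)$ and $\E\kappa^2\leq CK^2$.}

\head{Proof}
We drop the index $j$ from $e,h,A,\chi,\rho$.

Consider first the reflected wave. The map $x\mapsto x^*$ is $C^1$, and its Jacobian matrix is orthogonal up to $O(d)$. The reflection of $\chi w$ belongs to $H^1_0$ of the exterior collar, where $e$ is harmonic. Changing variables in $a_0(e^*,w)$ and using (2.2), we get
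\[
|a_j(e^*,w)|\leq C\int_{\Omega\cap\supp\chi}(\omega_0+d+\lambda^{-1})\,|(\gl e)(x^*)|\,|\gl w|\,dx .
\]
As in (3.1), $(\gl e)(x^*)$ has mean square at most $C\lambda m_j\rho^2$ on $\supp\chi$. The integral is therefore bounded by $\|\rho m_i^{-1}\gl w\|$ times a seminorm of $Y$ with mean square at most
\[
C\lambda\|(\omega_0+d+\lambda^{-1})\rho\|\leq C\varepsilon .
\]
This is acceptable in both (3.4) and (3.5).

As $e$ is harmonic, $a_j(e,w)=\cV_j(e,w)$. Then (2.2) and (3.1) complete the proof of (3.5). For (3.4) we write
\[
\cV_j(e,w)=\langle\dv A,ew\rangle-\sum_p\langle\partial_ph,\partial_pe\,w\rangle+\int(1+h)|A|^2ew-hA\cdot\nabla(ew).
\]
We have $\|\dv A\|_{H^{-1}}+\lambda\|\partial_ph\|_{H^{-1}}\leq C$. By (3.3) and Lemma 3.1, the first two terms satisfy (3.4) with a contribution $C\log\lambda\leq CK^2$ to $\E\kappa^2$. Since $|A|\leq K\lambda\omega$, the integral is at most
\[
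CK\big\|m_j^{-1}(|A||e|+|h||\gl e|)\big\|\,\big\|\omega m_i^{-1}\gl w\big\| .
\]
The first norm has mean square at most $C(\|A\|+\lambda\|h\|)\leq C$. \hfill$\square$

\sect{\S 4.\ Carleman Estimate and Exact CGO Solutions}

Let $\{i,j\}=\{1,2\}$. We consider two settings:
\begin{itemize}
\item[(A)] $G=\Omega_j$, $\Sigma=\Sigma_j$ and $\rho=\rho_j$;
\item[(B)] $G=\Omega_1$ or $\Omega_2$, $\Sigma=\emptyset$ and $\rho=0$.
\end{itemize}
For a bilinear form $a$ and $w\in H_0^1(G)$ put
\[
\cN_a(w)=\sup\big\{|a(v,w)|:\ v\in H^1(G),\ v|_\Sigma=0,\ \|v\|_j\leq1\big\}.
\]

\head{Lemma 4.1}
\emph{In either setting, for large $\lambda$ and all $w\in H_0^1(G)$,}
\[
[w]_i+\|\rho m_i^{-1}\gl w\|\leq C\cN_{a_0}(w).
\]

\head{Proof}
We take $i=1$; the other case follows on replacing $t$ by $-t$. Write $\cN=\cN_{a_0}(w)$, $\tau=\ell+\alpha$, $\tilde w=w/m_1$ and $\tilde v=v/m_2$. Up to a positive constant, $a_0(v,w)=\int\tilde v\,P\tilde w\,dt\,d\theta$, where $P$ acts on $e^{i\sigma t}\cH_k$ as multiplication by
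\[
p=(k+\alpha)^2-(\tau+i\sigma)^2=(k+\alpha+\tau+i\sigma)(k-\ell-i\sigma). \tag{4.1}
\]
Let $\tn{\cdot}$ be the norm on the cylinder with Fourier weight $(\sigma^2+(k+\alpha)^2+\tau^2)^{1/2}$. We have $\tn{\tilde w}\sim\|w\|_1$ and $\|v\|_2\leq C\tn{\tilde v}$.

\emph{Step 1: the radial derivative.} Put
\[
z=\tilde w-\tau\int_0^\infty e^{-\tau s}\tilde w(t+s,\theta)\,ds,\qquad \hat z=\frac{-i\sigma}{\tau-i\sigma}\,\hat{\tilde w}.
\]
A direct computation gives
\[
\operatorname{Re}\Big(p\,\frac{i\sigma}{\tau+i\sigma}\Big)=\frac{\sigma^2}{\tau^2+\sigma^2}\big(\sigma^2+(k+\alpha)^2+\tau^2\big).
\]
Hence $\operatorname{Re}\int\bar zP\tilde w=\tn z^2\geq\|\partial_t\tilde w\|^2$. Also $\tilde w=z+\tau\int_t^\infty z$, and $\tilde w$ is supported in a bounded interval of $t$. So $\tn{\tilde w}\leq C\lambda\tn z$.

Since $\partial_\nu r>0$ on $\Sigma$, there is $s_0>0$ such that $\tilde w(t+s,\theta)$ vanishes near $\Sigma$ for $0<s\leq s_0$. Truncate the integral defining $z$ at $s_0$. The resulting function $z'$ vanishes on $\Sigma$, and $\tn{z-z'}\leq e^{-\tau s_0}\tn{\tilde w}$. Testing with $v=m_2\overline{z'}$, we get
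\[
\tn z^2\leq C\cN\tn z+C\lambda^2e^{-\tau s_0}\tn z^2 .
\]
Thus $\tn z\leq C\cN$. With Poincar\'e's inequality in $t$,
\[
\|\tilde w\|+\|\partial_t\tilde w\|+\lambda^{-1}\|w\|_1\leq C\cN. \tag{4.2}
\]

\emph{Step 2: the boundary layer.} This step is needed only in setting (A). Integrate $\partial_t\tilde w$ along rays from the boundary, where $\tilde w=0$. Since $\int_0^\infty se^{-c\lambda s}ds\leq C\lambda^{-2}$, we obtain
\[
I_0:=\lambda\|e^{-c_0\lambda d}\tilde w\|_{L^2(\Omega\cap\supp\tilde\chi_2)}\leq C\|\partial_t\tilde w\|\leq C\cN .
\]
Let $I_1=\|\rho m_1^{-1}\nabla w\|$. Testing with $v=\rho^2m_1^{-2}\bar w\in H^1_0(G)$ gives $I_1^2\leq C\cN(I_0+I_1)+CI_0I_1$. Hence $\|\rho m_1^{-1}\gl w\|\leq C\cN$.

\emph{Step 3: all test functions.} For any $v\in H^1(G)$, the function $(1-\rho)v$ vanishes on $\Sigma$. By Step 2 and (4.2),
\[
|a_0(\rho v,w)|\leq C\|v\|_2\big(\|\rho m_1^{-1}\gl w\|+\lambda^{-1}\|w\|_1\big)\leq C\cN\|v\|_2 .
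\]
So $|\int\tilde vP\tilde w|\leq C\cN\tn{\tilde v}$ for all $\tilde v$. The modulus of the first factor in (4.1) is comparable to the weight defining $\tn\cdot$. The second factor and (4.2) then give $[w]_1\leq C\cN$. \hfill$\square$
\medbreak

The following estimate is the main point of the paper.

\head{Proposition 4.2}
\emph{In either setting, let $a=a_1$ or $a_2$. There is a closed subspace $\mathcal W\subset H_0^1(G)$, of codimension at most $C\delta N_\ell$, on which}
\[
[w]_i+\big\|(\omega+\rho)m_i^{-1}\gl w\big\|\leq C\cN_a(w). \tag{4.3}
\]

\head{Proof}
Write $a=a_0+\cV$ and $\Theta(w)=\|\omega m_i^{-1}\gl w\|$. By Lemma 4.1 and (2.2),
\[
[w]_i+\|\rho m_i^{-1}\gl w\|\leq C\cN_a(w)+C\Theta(w). \tag{4.4}
\]
The function $\omega$ is not uniformly small, so we first use ellipticity. Recall that $1+h_1,1+h_2\geq C^{-1}$, $|A_1|+|A_2|\leq C\lambda$ and $|\nabla m_i|\leq C\lambda m_i$. Hence there is a fixed $M$ such that, for $u\in H_0^1(G)$ and $v=m_i^{-2}\bar u$,
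\[
\operatorname{Re}\Big(a(v,u)+M\lambda^2\int vu\Big)\geq C^{-1}\|u\|_i^2, \tag{4.5}
\]
and the same holds for $a_0$.

Let $S=M\lambda^2(-\Delta+M\lambda^2)^{-1}$, with Dirichlet conditions on $\partial G$. Put $w'=Sw$ and $w''=w-w'$. For $v\in H^1_0(G)$ we have $a_0(v,w')=M\lambda^2\int vw''$, and therefore
\[
a(v,w'')+M\lambda^2\int vw''=a(v,w)-\cV(v,w').
\]
By (4.5), $\|w''\|_i\leq C\cN_a(w)+C\Theta(w')$. Consequently
\[
\Theta(w)\leq C\cN_a(w)+C\Theta(Sw). \tag{4.6}
\]
In view of (4.4) and (4.6), it suffices to find $\mathcal W$ on which $\Theta(Sw)\leq2\vartheta[w]_i$, where $\vartheta$ is a sufficiently small fixed number.

The operator $S$ satisfies
\[
\|Sf\|_i\leq C\lambda\|f/m_i\|,\qquad \sup_Gm_i^{-1}|\gl Sf|\leq C\lambda\sup_G|f/m_i|. \tag{4.7}
\]
The first bound follows from (4.5) for $a_0$. For the second, $(-\Delta+M\lambda^2)m_i\geq\frac12M\lambda^2m_i$ if $M$ is large, so the maximum principle bounds $Sf/m_i$. The gradient estimate for Poisson's equation on balls of radius $1/\lambda$, which holds up to a $C^2$ boundary, then bounds $\nabla Sf$.

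Split $w=w^\flat+w^\sharp$, where $w^\flat$ contains the spherical harmonics of degree at most $L\lambda$. Then $\|w^\sharp/m_i\|\leq C(L\lambda)^{-1}[w]_i$. By (4.7) we can fix $L$ so that $\Theta(Sw^\sharp)\leq\vartheta[w]_i$. By the Cauchy--Schwarz inequality and the addition theorem,
\[
\sup|w^\flat/m_i|^2\leq C[w]_i^2\sum_{k\leq L\lambda}N_k\int\frac{d\sigma}{1+\sigma^2+(k-\ell)^2}\leq C\lambda^{n-2}\log\lambda\;[w]_i^2 .
\]
Give $H_0^1(G)$ the Hilbert norm $[\,\cdot\,]_i$. By (4.7), for each $x\in G$ the map $w\mapsto m_i^{-1}\gl Sw^\flat(x)$ has squared norm at most $C\lambda^n\log\lambda$. So the operator $w\mapsto\omega m_i^{-1}\gl Sw^\flat$, with values in $L^2(G)$, has squared Hilbert--Schmidt norm at most
\[
C\|\omega\|^2\lambda^n\log\lambda\leq C\delta\lambda^{n-2},
\]
by (2.1). At most $C\vartheta^{-2}\delta\lambda^{n-2}$ of its singular values exceed $\vartheta$. Let $\mathcal W$ be the orthogonal complement of the corresponding singular vectors. \hfill$\square$

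\head{Proposition 4.3}
\emph{For $j=1,2$ there are a subspace $V_j\subset\cH_\ell$ of codimension at most $C\delta N_\ell$, and a linear map $\psi_j:\cH_\ell\to H^1(\Omega_j)$ vanishing on $V_j^\perp$, with the following properties. For $Y\in V_j$ the function}
\[
u_j=s_j^{-1}\big(f_j(Y)+\psi_j(Y)\big)
\]
\emph{solves $\dv(\gamma_j\nabla u_j)=0$ in $\Omega_j$ and vanishes on $\Sigma_j$. The function $\Psi_j(x)=m_j(x)^{-1}\ms(\gl\psi_j(x))$ satisfies}
\[
\|\Psi_j\|_{L^2(\Omega_j)}\leq C\kappa,\qquad \|\omega\Psi_j\|_{L^2(O_j)}\leq C(\varepsilon+\kappa/\lambda). \tag{4.8}
\]

\head{Proof}
Take $\mathcal W$ from Proposition 4.2 in setting (A), with $a=a_j$. By (3.4) and (4.3),
\[
|a_j(f_j(Y),w)|\leq C\Phi_j(Y)\cN_{a_j}(w),\qquad w\in\mathcal W .
\]
The Hahn--Banach theorem gives $\psi\in H^1(\Omega_j)$, vanishing on $\Sigma_j$, with
\[
a_j(f_j(Y)+\psi,w)=0\quad(w\in\mathcal W),\qquad \|\psi\|_j\leq C\Phi_j(Y).
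\]
We choose the solution $\psi=\psi(Y)$ of least norm, which is linear in $Y$. The functionals $a_j(f_j(Y)+\psi(Y),\cdot\,)$ on $H_0^1(\Omega_j)$ lie in the annihilator of $\mathcal W$, whose dimension is at most $C\delta N_\ell$. So they vanish for all $Y$ in a subspace $V'$ of at most that codimension. For these $Y$, $u_j$ is an exact solution.

Fix $\zeta\in C_c^\infty(\Omega_j)$ with $\zeta=1$ on $O_j$. Apply Proposition 4.2 again to $a_j$ on $\Omega_j$, now in setting (B) and with the roles of $m_i$ and $m_j$ exchanged. Call the resulting subspace $\mathcal W'$, and let
\[
V_j=\{Y\in V':\ \zeta\psi(Y)\in\mathcal W'\}.
\]
For $Y\in V_j$ and $v\in H^1(\Omega_j)$,
\[
a_j(v,\zeta\psi)=a_j(\zeta v,\psi)+O(\lambda^{-1}\|v\|_i\|\psi\|_j),\qquad a_j(\zeta v,\psi)=-a_j(\zeta v,f_j).
\]
By (3.5) and (4.3),
\[
\|\omega m_j^{-1}\gl(\zeta\psi)\|\leq C\Phi_j'(Y)+C\lambda^{-1}\Phi_j(Y).
\]
Let $\psi_j$ be $\psi$ composed with the orthogonal projection onto $V_j$. Summing the squares of our two bounds over an orthonormal basis of $V_j$, we obtain (4.8). \hfill$\square$

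\sect{\S 5.\ The Uniqueness Proof}

In this section $\cV=\cV_1-\cV_2$, with the integrals taken over $\Omega$. We begin with the integral identity.

\head{Proposition 5.1}
\emph{If $Y\in V_1$ and $Y'\in V_2$, then}
\[
\cV\big(f_1(Y)+\psi_1(Y),\,f_2(Y')+\psi_2(Y')\big)=0 .
\]

\head{Proof}
Write $u_j=v_j/s_j$ for the two solutions. Their traces on $\partial\Omega$ are supported in $\Gamma_D$ and $\Gamma_N$ respectively. By (1.4) and the symmetry of $\Lambda_{\gamma_2}$,
\[
\int_\Omega\gamma_1\nabla u_1\cdot\nabla u_2=\int_\Omega\gamma_2\nabla u_1\cdot\nabla u_2 .
\]
Since $s_1=s_2$ near $\partial\Omega$, the equation for $u_1$ lets us replace $u_2$ by $v_2/s_1$ on the left. Likewise we may replace $u_1$ by $v_1/s_2$ on the right. So $a_1(v_1,v_2)=a_2(v_1,v_2)$ on $\Omega$. The integration by parts which led to (2.2) gives $a_1-a_2=\cV$, with no boundary term because $A_1=A_2$ near $\partial\Omega$. \hfill$\square$
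\medbreak

Define the distribution
\[
Q=\Delta g+|\nabla\varphi_1|^2-|\nabla\varphi_2|^2\in H^{-1}(\R^n)+L^1(\R^n),
\]
which is supported in $\overline\Omega$. We compare the form of Proposition 5.1 with $T(Q)$ in the next two lemmas. All limits are taken along the sequence of Lemma 2.1.

\head{Lemma 5.2}
\emph{As forms on $\cH_\ell\times\cH_\ell$, $\ \E\,|\cV(f_1,f_2)-T(Q)|_1\to0$.}

\head{Proof}
The integrand of $\cV(v,w)$ is a bilinear expression in $\gl v$ and $\gl w$ with coefficients bounded by $C\omega_\Delta$. By (3.1), (3.2) and Lemma 2.1(iii),
\[
|\cV(f_1,f_2)-\cV(e_1,e_2)|_1\leq C\lambda^2\int_\Omega\omega_\Delta(\rho_1^2+\rho_2^2)\to0 .
\]
Next,
\[
\cV(e_1,e_2)=T(q_1-q_2)+\int(h_1-h_2)\nabla e_1\cdot\nabla e_2+R,
\]
where $R$ collects the terms containing a product $h_jA_j$. By (3.2), $|R|_1\leq C\lambda\sum_j\|h_j\|\|A_j\|\leq C\varepsilon$.

The middle term equals $-\sum_p\langle\partial_p(h_1-h_2),\partial_pe_1\,e_2\rangle$. Apply (3.3) with $w$ equal to $e_2(Y')$ times a fixed cutoff in $t$, so that $[w]_2\leq C\|Y'\|$. The $|\cdot|_2$ norm of this term is then at most $C\lambda\sum_p\cA_{\ell-1}(\partial_p(h_1-h_2))$. By Lemma 3.1 its average is at most $C\varepsilon\sqrt{\log\lambda}=C\delta$.

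Finally $A_j\to\nabla\varphi_j$ in $L^2$. So $q_1-q_2-Q$ is the sum of a term tending to zero in $H^{-1}$ and a term tending to zero in $L^1$. Lemma 3.1 gives $\E|T(q_1-q_2)-T(Q)|_1\to0$. \hfill$\square$

\head{Lemma 5.3}
$\E\,|T(Q)|_1\to0$.

\head{Proof}
For a form $L$, let $L^\circ$ be its composition with the orthogonal projections onto $V_1$ and $V_2$. Then $|L^\circ|_1\leq|L|_1$. By Proposition 5.1, (3.1) and (3.2),
\[
|\cV(f_1,f_2)^\circ|_1\leq C\int_\Omega\omega_0\big(\lambda\Psi_1+\lambda\Psi_2+\Psi_1\Psi_2\big).
\]
The first two terms contribute at most $C\varepsilon\kappa$, by (4.8). For the third, recall that $\Omega\subset O_1\cup O_2$. On $O_1$ we use the second bound of (4.8) for $\Psi_1$ and the first for $\Psi_2$. On $O_2$ we do the opposite. Thus
\[
|T(Q)^\circ|_1\leq C(\varepsilon\kappa+\kappa^2/\lambda)+|\cV(f_1,f_2)-T(Q)|_1. \tag{5.1}
\]
The average of the right side tends to zero, by $\E\kappa^2\leq CK^2$, (2.1) and Lemma 5.2.

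It remains to remove the projections. Let $Q'$ be smooth and supported in $X$. The form $T(Q')$ has operator norm at most $C\|Q'\|_{L^\infty}$, and $T(Q')-T(Q')^\circ$ has rank at most $C\delta N_\ell$. Hence
\[
|T(Q)|_1\leq|T(Q)^\circ|_1+2|T(Q-Q')|_1+C\delta\|Q'\|_{L^\infty}.
\]
Insert (5.1), average, and let $\lambda\to\infty$. If $Q'$ is a sufficiently fine mollification of $Q$, Lemma 3.1 makes $\E|T(Q-Q')|_1$ as small as we please, uniformly in $\lambda$. \hfill$\square$

\sect{The Proof of Theorem 1.1}

\noindent\textbf{Proof}\ \ Fix an even $k$ and $Y_*\in\cH_k$. Let $(Y_\iota)$ be a real orthonormal basis of $\cH_\ell$. Since $\int Z_\ell(\theta\cdot\theta')^2Y_*(\theta')\,d\theta'=W(\ell,\ell,k)Y_*(\theta)$, we have
\[
\sum_{\iota,\iota'}T(Q)(Y_\iota,Y_{\iota'})\int Y_*Y_\iota Y_{\iota'}\,d\theta=W(\ell,\ell,k)\,\langle Q,r^{2-n}Y_*(\theta)\rangle .
\]
The left side is the trace of a product of two matrices, and its modulus is at most $N_\ell|T(Q)|_1\|Y_*\|_{L^\infty}$. By Lemmas 2.2 and 5.3, $\langle Q,r^{2-n}Y_*\rangle=0$ for almost every $y\in B_0$, and by continuity for every $y\in B_0$. Expanding in spherical harmonics, we get
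\[
\langle Q,\Phi(\cdot-y)\rangle=0,\qquad y\in B_0, \tag{5.2}
\]
for every even $\Phi\in C^\infty(\R^n\setminus\{0\})$ which is homogeneous of degree $2-n$.

Choose coordinates $x=(x',x_n)$ in which $x_0=0$ and the line missing $\overline\Omega$ is $\{x'=0\}$. Let $P$ be a homogeneous polynomial of degree $\mu$, and put $f(x)=|x|^{2-n}P(x/|x|^2)$. This function is homogeneous of degree $2-n-\mu$ and has parity $(-1)^\mu$. Integrate it $\mu$ times in $x_n$, starting from $x_n=0$. We obtain an even function $\Phi$, smooth on $\{x'\neq0\}$ and homogeneous of degree $2-n$, with $\partial_n^\mu\Phi=f$. Multiply $\Phi$ by an even cutoff, homogeneous of degree zero, which vanishes near the axis and equals one near $\overline\Omega$. Then (5.2) applies. Differentiating it $\mu$ times in $y_n$ at $y=0$ gives $\langle Q,f\rangle=0$.

By the Weierstrass theorem in the variable $x/|x|^2$, such functions $f$ span a dense subspace of the $C^1$ functions on a compact neighbourhood of $\overline\Omega$. Therefore $Q=0$, that is,
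\[
\int-\nabla g\cdot\nabla\phi+\phi\,\nabla(\varphi_1+\varphi_2)\cdot\nabla g\,dx=0,\qquad\phi\in C_c^\infty(\R^n).
\]
By mollification and dominated convergence, this holds for every compactly supported $\phi\in H^1\cap L^\infty$. The choice $\phi=e^{\varphi_1+\varphi_2}g$ gives
\[
\int e^{\varphi_1+\varphi_2}|\nabla g|^2dx=0 .
\]
Since $g$ has compact support, $g=0$. Hence $\gamma_1=\gamma_2$. \hfill$\square$

\begin{thebibliography}{CJLT}

\bibitem[AAR]{AAR} G. E. Andrews, R. Askey and R. Roy, \emph{Special Functions}, Cambridge University Press, 1999.

\bibitem[B1]{B1} R. M. Brown, Global uniqueness in the impedance-imaging problem for less regular conductivities, \emph{SIAM J. Math. Anal.} 27 (1996).

\bibitem[B2]{B2} R. M. Brown, Recovering the conductivity at the boundary from the Dirichlet to Neumann map: a pointwise result, \emph{J. Inverse Ill-Posed Probl.} 9 (2001).

\bibitem[BT]{BT} R. M. Brown and R. H. Torres, Uniqueness in the inverse conductivity problem for conductivities with $3/2$ derivatives in $L^p$, $p>2n$, \emph{J. Fourier Anal. Appl.} 9 (2003).

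\bibitem[BU]{BU} A. L. Bukhgeim and G. Uhlmann, Recovering a potential from partial Cauchy data, \emph{Comm. Partial Differential Equations} 27 (2002).

\bibitem[Cal]{Cal} A. P. Calder\'on, On an inverse boundary value problem, in \emph{Seminar on Numerical Analysis and its Applications to Continuum Physics}, Rio de Janeiro, 1980.

\bibitem[CJLT]{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, Determining $W^{1,n}$ conductivities for Calder\'on's problem in $\R^n$, arXiv:2610.01529.

\bibitem[CR]{CR} P. Caro and K. M. Rogers, Global uniqueness for the Calder\'on problem with Lipschitz conductivities, \emph{Forum Math. Pi} 4 (2016).

\bibitem[GLPS]{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988).

\bibitem[H]{H} B. Haberman, Uniqueness in Calder\'on's problem for conductivities with unbounded gradient, \emph{Comm. Math. Phys.} 340 (2015).

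\bibitem[Hol]{Hol} Boundary measurements and unique continuation for scalar H\"older conductivities, preprint, arXiv:2612.10207.

\bibitem[HT]{HT} B. Haberman and D. Tataru, Uniqueness in Calder\'on's problem with Lipschitz conductivities, \emph{Duke Math. J.} 162 (2013).

\bibitem[K]{K} K. Knudsen, The Calder\'on problem with partial data for less smooth conductivities, \emph{Comm. Partial Differential Equations} 31 (2006).

\bibitem[KSU]{KSU} C. E. Kenig, J. Sj\"ostrand and G. Uhlmann, The Calder\'on problem with partial data, \emph{Ann. of Math.} 165 (2007).

\bibitem[KU]{KU} K. Krupchyk and G. Uhlmann, The Calder\'on problem with partial data for conductivities with $3/2$ derivatives, \emph{Comm. Math. Phys.} 348 (2016).

\bibitem[O1]{O1} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint, 2026, github.com/openai/math.

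\bibitem[PPU]{PPU} L. P\"aiv\"arinta, A. Panchenko and G. Uhlmann, Complex geometrical optics solutions for Lipschitz conductivities, \emph{Rev. Mat. Iberoamericana} 19 (2003).

\bibitem[R]{R} C. Rodriguez, A partial data result for less regular conductivities in admissible geometries, arXiv:1412.1387.

\bibitem[S]{S} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., American Mathematical Society, 2005.

\bibitem[SU]{SU} J. Sylvester and G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, \emph{Ann. of Math.} 125 (1987).

\bibitem[Z]{Z} G. Zhang, Uniqueness in the Calder\'on problem with partial data for less smooth conductivities, \emph{Inverse Problems} 28 (2012); arXiv:1206.5440.

\end{thebibliography}

\end{document}
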